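\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathbb H}
\newcommand{\Y}{\mathcal Y}
\newcommand{\V}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
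\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ot}{\otimes}
\newcommand{\vac}{\mathbf 1}

\begin{document}

\title{Chiral Yangians and Calogero--Moser spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For any star-shaped simply-laced generalized Cartan matrix $A$, we define a vertex algebra $\Y_A$ over $\C[\hbar]$ by explicit quadratic relations of Yangian type. We prove that $\Y_A$ is a flat and nontrivial deformation of the vacuum vertex algebra of a parabolic nilradical in the Kac--Moody current algebra in two variables. We realize $\Y_A$ as local cohomology of vector bundles on Calogero--Moser spaces, and show that its character is the genus zero Cauchy function of Hausel, Letellier and Rodriguez-Villegas. Thus $\Y_A$ has a PBW basis whose generators are counted by the conjectural mixed Hodge polynomials of character varieties of punctured spheres.
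\end{abstract}
\maketitle

\section{Introduction}

Yangians, their doubles and the associated vertex algebras are given by generators and relations. The first structural question about such an algebra is whether it is as large as its classical limit. In indefinite type this question has two parts, because the size of the classical limit must also be found.

Quantum vertex operator algebras go back to Etingof and Kazhdan \cite{EK}, and their $\hbar$-adic theory was developed by Li \cite{Li}. Kong and Li \cite{KL} attached to each symmetrizable generalized Cartan matrix $A$ a centrally extended double Yangian and an $\hbar$-adic weak quantum vertex algebra $\V_A(\ell)$. They showed that $\V_A(\ell)/\hbar\V_A(\ell)$ is a cyclic module for a Lie algebra $\widehat{\cL}_A$ defined by currents and Serre relations, and they left its size to be determined. In finite type $\widehat{\cL}_A$ is the affine Lie algebra \cite{Ga}.

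Currents in two variables lead to a second family of quantizations. For a finite-dimensional simple Lie algebra these are the affine Yangians and deformed double current algebras (see \cite{Gu}), with PBW theorems in \cite{Gu,GRW,YZ}. In type $A$ they are related to vertex algebras of $\mathcal W_\infty$ type \cite{CH,EP,Ue}. When the finite-dimensional Lie algebra is replaced by a Kac--Moody algebra of star-shaped type, Hall algebras of weighted projective lines and of Higgs sheaves suggest that a similar theory should exist (cf.\ \cite{Sc,SS}). We know of no presentation or PBW theorem for it in the literature.

Star-shaped diagrams also govern character varieties of punctured spheres. Hausel, Letellier and Rodriguez-Villegas \cite{HLRV1} defined rational functions $\HH_\mu(q,t)$ from a Cauchy sum $\Omega$ of Macdonald polynomials. They conjectured that these have nonnegative coefficients and give the mixed Hodge polynomials of these varieties. The specialization $\HH_\mu(q,0)$ is a Kac polynomial \cite{HLRV2}, and Mellit \cite{Me} proved that $\HH_\mu$ is a polynomial. See \cite{SV} for recent progress on the pure part of the related conjecture for closed surfaces.

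In this paper we answer both parts of the question above for currents in two variables and all star-shaped diagrams. These include the types $A$, $D$, $E$, the affine types $\widetilde D_4,\widetilde E_6,\widetilde E_7,\widetilde E_8$, and indefinite types such as $E_{10}$ and $E_{11}$. We define a vertex algebra $\Y_A$ over $\C[\hbar]$, which we call a \emph{chiral Yangian}. Its simplest relation is
\begin{align}\label{eq:intro}
&\Big(y_1-y_2-\frac{2\hbar}{x_1-x_2}\Big)e(x_1,y_1)e(x_2,y_2)\\
&\qquad=\Big(y_1-y_2+\frac{2\hbar}{x_2-x_1}\Big)e(x_2,y_2)e(x_1,y_1),\nonumber
\end{align}
where $e(x,y)$ is a generating series of fields in $x$. This is the double Yangian relation (DY6) of \cite{KL}, with $\hbar$ replaced by a propagator. Our main result, Theorem \ref{thm:main}, has three parts:
\begin{itemize}
\item $\Y_A$ is a free $\C[\hbar]$-module;
\item $\Y_A/\hbar\Y_A$ is the vacuum vertex algebra of the nilradical $\fu$ attached to the central node in the current algebra over $\C[x^{\pm1},y]$;
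\item the character of $\Y_A/\hbar\Y_A$ is $\Omega$.
\end{itemize}
It follows that $\Y_A$ is freely generated, with generators counted by the $\HH_\mu$. Setting $\hbar=0$ gives the root multiplicities of the current algebra, and hence the positivity of $\HH_\mu$. Removing the variable $y$ as well gives the root multiplicities of $\widehat{\cL}_A$.

We now describe the method and its sources. Following Feigin and Stoyanovsky \cite{FS}, we study $\Y_A$ through its correlation functions. The defining relations constrain these only where two points collide. We show that the constraints describe, in codimension one, a vector bundle on the Calogero--Moser deformation of the Hilbert scheme of the plane. A vanishing theorem for tensor powers of the Procesi bundle shows that collisions of higher codimension contribute nothing further. The graded pieces of $\Y_A$ are then local cohomology groups along a Lagrangian, and flatness follows because all other local cohomology vanishes. We rely on Haiman's theorems \cite{H1,H2}, whose relevance to currents in two variables was discovered by Feigin and Loktev \cite{FL}. Calogero--Moser spaces and deformations of Procesi bundles are treated in \cite{Wi,EG,Lo}. Reading a plethystic logarithm as the count of free generators of a vertex algebra is an idea of Dotsenko and Mozgovoy \cite{DM}, who worked in one variable.

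The scope of the result is as follows. The nilradical $\fu$ contains all positive root spaces except finitely many real ones, but we do not quantize the Levi part or form the double. We treat only star-shaped diagrams. We do not prove the flatness of $\V_A(\ell)$ itself, nor the Hodge-theoretic part of the conjecture of \cite{HLRV1}.

Section 2 collects known results. Section 3 studies the current algebra and its vacuum vertex algebra. Section 4 contains the geometry. In Section 5 we define $\Y_A$ and prove the main results. Two elementary lemmas are placed in the Appendix.

We work over $\C$ and write $\N$ for the nonnegative integers. Binomials $(a+b)^j$ in formal variables are expanded in nonnegative powers of $b$. The variables $x$, $y$ and $\hbar$ have bidegrees $(1,0)$, $(0,1)$ and $(1,1)$, recorded in characters by $q$, $t$ and $qt$. We call the two components the $q$-degree and the $t$-degree.

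\section{Vertex algebras, Macdonald polynomials and Hilbert schemes}

\subsection{Vertex algebras}
We follow \cite{LL}, allowing a commutative $\C$-algebra as scalars. We write $Y(u,x)=\sum_j u_{(j)}x^{-j-1}$. Let $\mathcal W$ be a vertex algebra and let $f=\sum_i\zeta^{j_i}u_i\ot u_i'$ be an element of $(\mathcal W\ot\mathcal W)[\zeta^{\pm1}]$. We call $f$ \emph{regular} if
$$\sum_i\zeta^{j_i}Y(u_i,\zeta)u_i'\in\mathcal W[[\zeta]].$$
By the Jacobi identity, $f$ is regular if and only if
\begin{align}\label{eq:reg}
&\sum_i(x_1-x_2)^{j_i}Y(u_i,x_1)Y(u_i',x_2)\\
&\qquad=\sum_i(-x_2+x_1)^{j_i}Y(u_i',x_2)Y(u_i,x_1)\nonumber
\end{align}
holds on $\mathcal W$. In that case \eqref{eq:reg} holds on every $\mathcal W$-module.

We use the existence theorem \cite[\S5.7]{LL}: mutually local, translation covariant fields which are regular on a cyclic vacuum vector define a vertex algebra. We also use the existence of the free vertex algebra on generators with prescribed orders of locality \cite{Ro}.

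\subsection{The Cauchy function}
Fix $k\ge1$ and $N_1,\dots,N_k\ge2$. Let $V_j$ be a vector space of dimension $N_j$, and let $\mathbf w_j=(w_{j,1},\dots,w_{j,N_j})$ be the eigenvalues of its diagonal torus. Characters will record these variables as well as $q$ and $t$. Set
\begin{equation}\label{eq:Omega}
\Omega=\sum_{n\ge0}\Omega_n,\qquad
\Omega_n=\sum_{|\lambda|=n}\frac{\prod_{j=1}^k\widetilde H_\lambda(\mathbf w_j;q,t)}{\prod_{s\in\lambda}(q^{a+1}-t^{l})(q^{a}-t^{l+1})},
\end{equation}
where $\widetilde H_\lambda$ is the modified Macdonald polynomial and $a,l$ are the arm and leg of the box $s$. Define $\HH_\mu(q,t)$ by
\begin{equation}\label{eq:H}
\Omega=\Exp\Big(\sum_\mu\frac{\HH_\mu(q,t)\,\mathbf w^\mu}{(q-1)(1-t)}\Big).
\end{equation}
Here $\Exp$ is the plethystic exponential, and $\mu=(\mu^1,\dots,\mu^k)$ runs over tuples with $\mu^j\in\N^{N_j}$ and $|\mu^1|=\dots=|\mu^k|\ge1$. In the notation of \cite{HLRV1} this is $\HH_\mu(\sqrt q,\sqrt t)$ in genus zero. We expand $\Omega$ with coefficients in $\Q((q^{-1}))[[t]]$.

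\subsection{Hilbert schemes}
Let $H_n$ be the Hilbert scheme of $n$ points in $\C^2$ and $\pi:H_n\to(\C^2)^n/\fS_n$ the Hilbert--Chow morphism. Let $\cB$ be the tautological bundle and $\cO(1)=\det\cB$. The \emph{Procesi sheaf} $\cP$ is the direct image on $H_n$ of the structure sheaf of the reduced fiber product of $H_n$ and $(\C^2)^n$ over $(\C^2)^n/\fS_n$. It is globally generated by construction. For a finite-dimensional $\fS_n$-module $W$, put $\cP_W=(\cP\ot W)^{\fS_n}$.

We need the following facts; see \cite{Na,H1,H2}. The third is a consequence of the derived equivalence of \cite{BKR,H2}; see also \cite{Lo}.

\begin{enumerate}
\item[(H1)] $H_n$ is smooth of dimension $2n$ and $\pi$ is projective. The fiber over a cycle with $\nu$ distinct points has dimension $n-\nu$.
\item[(H2)] $\cP$ is a vector bundle, $\cP_{\rm triv}=\cO$, $\cP_{\rm sgn}=\cO(1)$, and $\cP\ot\cO(-1)\cong\cP^*$ as vector bundles.
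\item[(H3)] $H^i(H_n,\cP^*\ot\cP)=0$ for $i>0$.
\item[(H4)] At the torus fixed point $\lambda$, the fibers of $\cP_{V_j^{\ot n}}$ and $\cO(1)$ have characters $\widetilde H_\lambda(\mathbf w_j;q,t)$ and $\prod_{s\in\lambda}q^at^l$. For an equivariant vector bundle $\cF$,
$$\sum_i(-1)^i\ch H^i(H_n,\cF)=\sum_{|\lambda|=n}\frac{\ch\cF|_\lambda}{\prod_{s\in\lambda}(1-q^{-a}t^{l+1})(1-q^{a+1}t^{-l})}.$$
\end{enumerate}
Define
$$\cE_n=\cP_{V_1^{\ot n}}\ot\cdots\ot\cP_{V_k^{\ot n}}\ot\cO(-1).$$
By (H4), as rational functions,
\begin{equation}\label{eq:chi}
\sum_i(-1)^i\ch H^i(H_n,\cE_n)=(-1)^n\Omega_n.
\end{equation}

\section{Kac--Moody current algebras}

\subsection{A quadratic presentation}
Let $A=(a_{ii'})$ be the Cartan matrix of the tree with central node $0$ and $k$ legs, where the $j$-th leg has nodes $(j,1),\dots,(j,N_j-1)$ and $(j,1)$ is joined to $0$. Let $R$ be a commutative unital $\C$-algebra.

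\begin{de}
The Lie algebra $\cL_A(R)$ is generated by the central subspace $\Omega^1_R/dR$ and by elements $e_i^\pm(a),h_i(a)$, linear in $a\in R$, subject to
\begin{align*}
&\text{(C1)}\quad [h_i(a),h_{i'}(b)]=a_{ii'}\,\overline{b\,da},\\
&\text{(C2)}\quad [h_i(a),e_{i'}^\pm(b)]=\pm a_{ii'}e_{i'}^\pm(ab),\\
&\text{(C3)}\quad [e_i^+(a),e_{i'}^-(b)]=\delta_{ii'}\big(h_i(ab)+\overline{b\,da}\big),\\
&\text{(C4)}\quad [e_i^\pm(a),e_{i'}^\pm(b)]=0\quad\text{if }a_{ii'}\ge0,\\
&\text{(C5)}\quad [e_i^\pm(ac),e_{i'}^\pm(b)]=[e_i^\pm(a),e_{i'}^\pm(bc)]\quad\text{if }a_{ii'}=-1,\\
&\text{(C6)}\quad [e_i^\pm(a),[e_i^\pm(b),e_{i'}^\pm(c)]]=0\quad\text{if }a_{ii'}=-1.
\end{align*}
\end{de}

For $R=\C[x^{\pm1}]$ this is the Lie algebra $\widehat{\cL}_A$ of \cite{KL}. The algebra $\cL_A(R)$ is graded by the root lattice. The \emph{degree} of a weight is its coefficient of $\alpha_0$. Let $\fu(R)=\bigoplus_{n\ge1}\fu_n(R)$ be the part of positive degree.

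Put $V=V_1\ot\cdots\ot V_k$. For $J\subset\{1,\dots,k\}$ and $-1\le m\le k-1$, set
$$V_J=\bigotimes_{j\in J}{\textstyle\bigwedge^2}V_j\ot\bigotimes_{j\notin J}S^2V_j,\qquad V^{[m]}=\bigoplus_{|J|=m+1}V_J.$$
Then $V\ot V=\bigoplus_mV^{[m]}$, and the flip acts on $V^{[m]}$ by $(-1)^{m+1}$. Let $I$ be the kernel of multiplication $R\ot R\to R$, with $I^m=R\ot R$ for $m\le0$.

\begin{prop}\label{prop:quad}
We have $\fu_1(R)=V\ot R$. The Lie algebra $\fu(R)$ is generated by $V\ot R$, subject only to the relation that the bracket vanishes on $\bigoplus_mV^{[m]}\ot I^m$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:tri}, $\cL_A(R)$ has a triangular decomposition, and its positive part $\fn$ is presented by (C4)--(C6). The operators ${\rm ad}\,e_i^\pm(1)$ are locally nilpotent, so the usual reflection automorphisms permute the root spaces. Let $\mathfrak g$ be the derived Kac--Moody algebra of $A$. The map $\cL_A(R)\to\mathfrak g\ot R$ commutes with these automorphisms and is bijective on simple root spaces. Hence it is bijective on all real root spaces.

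Let $\mathfrak l=\bigoplus_j\mathfrak{sl}(V_j)\subset\mathfrak g$ correspond to the legs, and let $W_0$ be its Weyl group. By induction on height and (C4), a weight of $\fn$ of degree $0$ is $W_0$-conjugate to a simple root. A weight of degree $1$ is $W_0$-conjugate to $\alpha_0$, since $-\alpha_0$ restricts to a minuscule weight of $\mathfrak l$. So in degrees $0$ and $1$ the algebra $\fn$ agrees with its image in $\mathfrak g\ot R$. In particular $\fu_1(R)=V\ot R$, where $e=e_0^+$ is the lowest weight vector of $V$.

Let $K\subset\bigwedge^2\fu_1(R)$ be the kernel of the bracket. It is stable under $\mathfrak l\ot R$. Let $K'$ be the antisymmetric part of $\bigoplus_mV^{[m]}\ot I^m$. An element $g\ot a$ with $g\in\mathfrak{sl}(V_j)$ acts on $V^{\ot2}\ot R^{\ot2}$ by
\begin{equation}\label{eq:act}
\tfrac12(g_1+g_2)(a_1+a_2)+\tfrac12(g_1-g_2)(a_1-a_2),
\end{equation}
where subscripts indicate tensor factors. The first term preserves $V_J$. The second adds $j$ to $J$ or removes it, and multiplies by an element of $I$. Hence $K'$ is stable under $\mathfrak l\ot R$.

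The defining relations of $\fn$ have degree at most $2$. Those of degree $2$ are $e(a)\wedge e(b)$ and $e(a)\wedge[e(b),e^+_{j,1}(c)]$, and they lie in $K'$. Let $F$ be the free Lie algebra on $V\ot R$ and $\fn_0$ the degree zero part of $\fn$. Then $\fn_0\ltimes F/(K')$ satisfies all relations of $\fn$. It remains to prove $K'\subset K$, for then the natural maps between $\fn$ and $\fn_0\ltimes F/(K')$ are mutually inverse.

The $V_J$ are pairwise non-isomorphic simple $\mathfrak l$-modules, so $K=\bigoplus_JV_J\ot K_J$ with $K_J\subset R\ot R$. By the relations of degree $2$, $K_\emptyset$ consists of all antisymmetric tensors and $K_{\{j\}}$ of all symmetric ones. By \eqref{eq:act}, $(a_1-a_2)K_J\subset K_{J\cup\{j\}}$ for $j\notin J$. So for $|J|=m+1\ge1$, the space $K_J$ contains the product of any symmetric tensor with any $m$ factors of the form $a_1-a_2$. These products span the part of $I^m$ on which the flip acts by $(-1)^m$. Thus $K'\subset K$.
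\end{proof}

In particular $\prod_jGL(V_j)$ acts on $\fu(R)$. The torus weight $\mathbf w^\mu$ in degree $n$ corresponds to the root lattice element
$$\beta(\mu)=n\alpha_0+\sum_{j,\nu}(\mu^j_{\nu+1}+\dots+\mu^j_{N_j})\,\alpha_{j,\nu}.$$

\subsection{The vacuum vertex algebra}
From now on put $\fu=\fu(\C[x,y])$ and $\widehat\fu=\fu(\C[x^{\pm1},y])$. The degree $n$ part of the free Lie algebra on $V\ot R$ is a module over $(R^{\ot n})^{\fS_n}$, and the relations form a submodule. So $\fu_n$ and $\widehat\fu_n$ are modules over symmetric functions in $(x_1,y_1),\dots,(x_n,y_n)$. Put $\bar x=\frac1n\sum x_i$ and $\bar y=\frac1n\sum y_i$. The derivations $\partial_x,\partial_y$ of $R$ act on $\fu$. Let $\fp_n\subset\fu_n$ be their common kernel.

\begin{lem}\label{lem:p}
The space $\fp_n$ is a finite-dimensional polynomial $GL_2$-module, and
$$\fu_n=\C[\bar x,\bar y]\ot\fp_n,\qquad\widehat\fu_n=\C[\bar x^{\pm1},\bar y]\ot\fp_n.$$
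\end{lem}

\begin{proof}
The operators $\bar x,\bar y,\partial_x,\partial_y$ satisfy the Weyl relations on $\fu_n$, and $\partial_x,\partial_y$ are locally nilpotent. This gives the first decomposition. By Lemma \ref{lem:supp}, $\fu_n$ is finitely generated over $\C[\bar x,\bar y]$, so $\dim\fp_n<\infty$. The group $GL_2$ acts through its linear action on $x,y$.

The presentation in Proposition \ref{prop:quad} commutes with localization, so $\widehat\fu_n$ is obtained from $\fu_n$ by inverting $x_1\cdots x_n$. By Lemma \ref{lem:supp}, $x_1\cdots x_n-\bar x^n$ acts nilpotently. So we may invert $\bar x$ instead.
\end{proof}

\begin{prop}\label{prop:vac}
The module $\V=U(\widehat\fu)\ot_{U(\fu)}\C$ is a vertex algebra. It is freely generated by the fields $w(z)=\sum_j(\bar x^jw)z^{-j-1}$, where $w$ runs over a basis of $\bigoplus_n\C[\bar y]\ot\fp_n$, and
\begin{equation}\label{eq:chV}
\ch\V=\Exp\Big(\sum_{n\ge1}\frac{\ch\fp_n}{(q-1)(1-t)}\Big).
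\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lem:p} and the PBW theorem, the ordered monomials in the elements $\bar x^jw$ with $j<0$ form a basis of $\V$. This gives \eqref{eq:chV}. It also shows that $q$-degrees are bounded above in each degree $n$, so the $w(z)$ are fields. They are covariant for $T=-\partial_x$ and regular on the vacuum. The difference between the centers of mass of two groups of points vanishes on the small diagonal, so the fields are mutually local by Lemma \ref{lem:supp}. The existence theorem applies.
\end{proof}

\section{Serre elements and Procesi bundles}

In this section $\K=\C[\hbar]/(\hbar^r)$ for a fixed $r\ge1$. In Subsection \ref{ss:serre} we also allow $\K=\C[\hbar]$.

\subsection{Serre elements}\label{ss:serre}
Put
$$\zeta=x_1-x_2,\qquad p=y_1-y_2,\qquad\theta_\pm=p\pm\frac{2\hbar}{\zeta}.$$

\begin{de}
A \emph{Serre element} is an element of $V^{\ot2}[y_1,y_2,\zeta^{\pm1}]\ot\K$ of the form
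\begin{equation}\label{eq:serre}
v\,(y_1+y_2)^d\,\zeta^{|m-b+c|}\,\theta_+^b\,\theta_-^c\qquad(v\in V^{[m]},\ b,c,d\in\N).
\end{equation}
Let $\cR$ be the span of the Serre elements over $\K[x_1+x_2,\zeta^2]$.
\end{de}

\begin{lem}\label{lem:serre}
\begin{enumerate}
\item Every element of $\cR$ is antisymmetric under the flip. The space $\cR$ is stable under multiplication by $y_1+y_2$, $\zeta\theta_\pm$ and $\theta_+\theta_-$.
\item If $g\in V^{\ot2}[y_1,y_2]$ has degree at most $d$, then $\zeta^{k+d}g\in\cR+\zeta\cR$.
\item Modulo $\hbar$, the space $\cR$ is spanned over $\C[x_1+x_2,y_1+y_2]$ by the elements $v\zeta^ap^d$ with $v\in V^{[m]}$ and $a+d-m\in2\N$. This is the antisymmetric part of $\bigoplus_mV^{[m]}\ot I^m$ for $R=\C[x,y]$.
\end{enumerate}
\end{lem}

\begin{proof}
Over $\K[x_1+x_2,y_1+y_2]$, the space $\cR$ is spanned by the $v\zeta^a\theta_+^b\theta_-^c$ with $a-|m-b+c|\in2\N$. The flip changes the signs of $\zeta$ and $\theta_\pm$, and (1) follows. For (2), note that $|m|\le k$ and
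$$\zeta^{|m|+d}p^dv=\zeta^{|m|}(\zeta\theta_+-2\hbar)^dv\in\cR.$$
For (3), the condition on $a,b,c$ implies $a+b+c-m\in2\N$. Conversely, given $a$ and $d$ with $a+d-m\in2\N$, choose $b+c=d$ with $b-c$ as close to $m$ as possible. Then $|m-b+c|$ equals $m-d$ if $d\le m$, and equals $0$ or $1$ otherwise. In each case $a-|m-b+c|\in2\N$.
\end{proof}

Fix $n\ge1$ and set
$$O=\C[x_1,\dots,x_n],\quad\Lambda=O^{\fS_n},\quad\delta=\prod_{a<b}(x_a-x_b),\quad O_\circ=O[\delta^{-1}],$$
$$N=V^{\ot n}\ot O_\circ[y_1,\dots,y_n]\ot\K.$$
For $n\ge2$, let $O_{12}$ be obtained from $O$ by inverting all $x_a-x_b$ with $\{a,b\}\ne\{1,2\}$. Let $\Lambda_{12}\subset O_{12}$ be the invariants of the transposition $(1\,2)$. Then $\Lambda_{12}$ is \'etale over $\Lambda$, and the image of $\Spec\Lambda_{12}$ in $\Spec\Lambda$ has complement of codimension at least $2$. Define
\begin{align*}
N_{12}&=\Lambda_{12}\cdot\big(\cR\ot V^{\ot(n-2)}[y_3,\dots,y_n]\big)\subset N,\\
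M&=\{f\in N_{12}\mid f\text{ is antisymmetric under }\fS_n\}.
\end{align*}
For $n=1$ put $M=N$ and omit all conditions involving the pair $1,2$. The space $M$ is a bigraded module over $\Lambda\ot\K$ with an action of $\prod_jGL(V_j)$.

\subsection{A vanishing theorem}

\begin{prop}\label{prop:van}
For $b\ge1$, the sheaf $R^b\pi_*\cE_n$ is supported on cycles with at most $n-b-2$ distinct points.
\end{prop}

\begin{proof}
Put $\cF_i=\cP^*\ot\cP^{\ot i}$. By (H2), $\cE_n$ is a direct summand of a sum of copies of $\cF_{k-1}$. Fix a cycle over which the fiber of $\pi$ has dimension $d$, and let $T^b$ denote the stalk of $R^b\pi_*$ there. By (H1) it suffices to prove $T^b(\cF_i)=0$ for all $i$ and all $b\ge\max(1,d-1)$.

The functor $T^b$ vanishes on coherent sheaves for $b>d$, so $T^d$ is right exact. By (H3), and since $\cO$ is a summand of $\cP$, we have $T^b(\cF_0)=T^b(\cF_1)=0$ for $b\ge1$. Choose an exact sequence
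\begin{equation}\label{eq:Q}
0\to\mathcal Q\to\cO^{\oplus s}\to\cP\to0.
\end{equation}
Each $\cF_i$ is a quotient of a sum of copies of $\cF_0$. Hence $T^d(\cF_i)=0$ if $d\ge1$.

Now let $d\ge2$. Tensoring \eqref{eq:Q} with $\cF_0$ places $T^d(\cF_0\ot\mathcal Q)$ between $T^{d-1}(\cF_1)=0$ and $T^d(\cF_0)^{\oplus s}=0$. So it vanishes. By right exactness, $T^d(\cF_i\ot\mathcal Q)=0$ for all $i$. Tensoring \eqref{eq:Q} with $\cF_i$ now shows that $T^{d-1}(\cF_i)^{\oplus s}\to T^{d-1}(\cF_{i+1})$ is surjective. Induction on $i$ finishes the proof.
\end{proof}

\subsection{The Calogero--Moser deformation}
Let $\cH_n$ be the moduli scheme over $\K$ of quadruples $(X,Y,\xi,\eta)$. Here $X,Y$ are endomorphisms of a rank $n$ bundle $\cB$, $\xi$ is a vector which is cyclic for $X$ and $Y$, $\eta$ is a covector, and
\begin{equation}\label{eq:CM}
[X,Y]+\hbar=\xi\eta.
\end{equation}
This scheme is smooth over $\K$. Its reduction modulo $\hbar$ is $H_n$, on which $\eta=0$; see \cite{Na}. The characteristic polynomial of $X$ defines $\varpi:\cH_n\to\Spec\Lambda$. By (H1), the fibers of $\varpi$ have dimension at most $n$. So taking preimages under $\varpi$ does not decrease codimension. The group $\mathbb G_m$ acts on $\cH_n$ over $\Lambda$ by scaling $Y$, $\eta$ and $\hbar$, and this action defines the $t$-degree.

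Suppose that after a base change the characteristic polynomial of $X$ splits into pairwise coprime factors. Then $X$ is block diagonal. The diagonal blocks of a quadruple again satisfy \eqref{eq:CM}, and the off-diagonal blocks of $Y$ are uniquely determined by $X_aY_{ab}-Y_{ab}X_b=\xi_a\eta_b$. Cyclicity can be tested modulo $\hbar$, where it is a condition on each block separately. We obtain two compatible descriptions.

\begin{enumerate}
\item[(F1)] Over $O_\circ$, the scheme $\cH_n$ becomes $\Spec(O_\circ[y_1,\dots,y_n]\ot\K)$, with
$$X={\rm diag}(x_a),\quad\xi=(1,\dots,1)^{\rm t},\quad Y_{aa}=y_a,\quad Y_{ab}=\frac{\hbar}{x_a-x_b}.$$
\item[(F2)] Over $\Lambda_{12}$, it becomes the corresponding open subscheme of $\cH_2\times\Spec\C[x_3,y_3,\dots,x_n,y_n]$.
\end{enumerate}
For $n=2$, (F1) trivializes $\det\cB$, so sections of its powers become functions.

\begin{lem}\label{lem:two}
For $m\ge-1$, the sections of $(\det\cB)^m$ on $\cH_2$ are spanned over $\K[x_1+x_2,y_1+y_2]$ by the functions $\zeta^a\theta_+^b\theta_-^c$ with $a-|m-b+c|\in2\N$.
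\end{lem}

\begin{proof}
The sections $X\xi\wedge\xi=\zeta$ and $Y\xi\wedge\xi=\theta_+$ generate $\det\cB$. The functions
\begin{gather*}
\zeta^2=2\tr X^2-(\tr X)^2,\qquad\theta_+\theta_-=2\tr Y^2-(\tr Y)^2,\\
\zeta\theta_\pm=2\tr XY-\tr X\tr Y\pm2\hbar
\end{gather*}
are regular on $\cH_2$. Hence $\zeta$ and $\theta_-$ define sections of $(\det\cB)^{-1}$. Taking products shows that all the listed functions are sections of $(\det\cB)^m$.

The variety $H_2$ is the product of $\C^2$ with the total space of $\cO_{\mathbb P^1}(-2)$. So $H^0(H_2,\cO(m))$ is spanned over $\C[x_1+x_2,y_1+y_2]$ by the $\zeta^ap^d$ with $a+d-m\in2\N$. By Lemma \ref{lem:serre}(3) these are reductions of listed functions. Induction on $r$ completes the proof.
\end{proof}

\begin{prop}\label{prop:bundle}
There is a vector bundle $\cE$ on $\cH_n$ which reduces to $\cE_n$ modulo $\hbar$, such that
$$H^0(\cH_n,\cE)=M,\qquad O_\circ\ot_\Lambda M=N,\qquad\Lambda_{12}\ot_\Lambda M=N_{12}.$$
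For $r=1$ the first identification respects the bigrading and the action of $\prod_jGL(V_j)$.
\end{prop}

\begin{proof}
Let $W$ be an $\fS_n$-module and let $\Lambda'$ be one of $\Lambda,\Lambda_{12},O_\circ$. After base change to $\Lambda'$, (H3) gives $\Ext^i(\cP_W,\cP_W)=0$ for $i>0$. Moreover $\End\cP_W$ has only nonnegative $t$-degrees, since it embeds in $\End W\ot O_\circ[y_1,\dots,y_n]$.

Consider lifting $\cP_W$ equivariantly for $\mathbb G_m$ from order $\hbar^i$ to order $\hbar^{i+1}$, where $i\ge1$. Obstructions, choices and automorphisms lie in the $\mathbb G_m$-invariants of $\hbar^i\Ext^2$, $\hbar^i\Ext^1$ and $\hbar^i\End$, respectively. All three vanish. So over each $\Lambda'$ the bundle $\cP_W$ has an equivariant lift, unique up to a \emph{unique} equivariant isomorphism inducing the identity modulo $\hbar$. Let $\widetilde\cP_W$ be the lift over $\Lambda$.

Over $O_\circ$, the bundle $\cP_W$ is $W\ot\cO$. Formation of the reduced fiber product commutes with \'etale base change, and $\cP=\cO\oplus\cO(1)$ for $n=2$. So over $\Lambda_{12}$ the bundle $\cP_W$ is $(W^+\ot\cO)\oplus(W^-\ot\cO(1))$, where $W^\pm$ are the eigenspaces of $(1\,2)$ and $\cO(1)$ is pulled back from $H_2$. By uniqueness, $\widetilde\cP_W$ becomes
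$$W\ot\cO\ \text{ in (F1)},\qquad(W^+\ot\cO)\oplus(W^-\ot\det\cB)\ \text{ in (F2)},$$
with $\cB$ pulled back from $\cH_2$. Again by uniqueness, the first identification is $\fS_n$-equivariant, and the second restricts to the first.

Put $\cE=\bigotimes_j\widetilde\cP_{V_j^{\ot n}}\ot\widetilde\cP_{\rm sgn}^{-1}$. Its sections over $O_\circ$ form $N$. Those which descend to the locus $\delta\ne0$ of $\Spec\Lambda$ are the antisymmetric elements. In (F2) the bundle $\cE$ becomes
$$\bigoplus_mV^{[m]}\ot V^{\ot(n-2)}\ot(\det\cB)^m.$$
By Lemma \ref{lem:two} its sections over $\Lambda_{12}$ form $N_{12}$. Hence $M$ is the space of sections of $\cE$ over the preimage of the image of $\Spec\Lambda_{12}$. The complement of this open set has codimension at least $2$, and $\cE$ is an iterated extension of vector bundles on the smooth variety $H_n$. So $M=H^0(\cH_n,\cE)$. The other two equalities follow by flat base change. For $r=1$ all identifications are the natural ones, so they are equivariant.
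\end{proof}

\subsection{Local cohomology}
Let $\fm$ be the graded maximal ideal of $\Lambda$, and let $L=\varpi^{-1}(0)$. For each $t$-degree, the corresponding component of $H^b(H_n,\cE_n)$ is finitely generated over $\Lambda$, because $\pi$ is projective. The same then holds for $M$.

\begin{prop}\label{prop:loc}
We have $H^n_\fm(M)=H^n_L(\cH_n,\cE)$. The kernel of $\hbar^{r-1}$ on this space is the image of $\hbar$. For $r=1$ its character is $\Omega_n$.
\end{prop}

\begin{proof}
Let $\cF$ be any of the sheaves $\hbar^i\cE/\hbar^j\cE$. It is an iterated extension of copies of $\cE_n$. As $L$ has codimension at least $n$, we have $H^i_L(\cF)=0$ for $i<n$. Consider the spectral sequence
$$H^a_\fm(H^b(\cF))\Longrightarrow H^{a+b}_L(\cF).$$
For $b\ge1$, Proposition \ref{prop:van} shows that the $\Lambda$-module $H^b(\cF)$ is supported in dimension at most $n-b-2$. Thus all terms with $b\ge1$ and $a+b\ge n-1$ vanish, as do those with $a>n$. It follows that
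$$H^n_L(\cF)=H^n_\fm(H^0(\cF)),\qquad H^i_L(\cF)=0\quad(i\ne n).$$
So $H^n_L$ is exact on short exact sequences of these sheaves.

Multiplication by $\hbar^{r-1}$ on $\cE$ is the composite $\cE\twoheadrightarrow\cE/\hbar\cE\hookrightarrow\cE$. The kernel of the first map is the image of $\hbar$. Applying $H^n_L$ gives the second assertion.

For a finitely generated graded $\Lambda$-module, the alternating sum of the characters of its local cohomology modules is the expansion at $q=\infty$ of its Hilbert series. This is clear for free modules and follows in general by taking a finite free resolution. Apply it to each $t$-homogeneous weight component of each $H^b(H_n,\cE_n)$. Then \eqref{eq:chi} gives $(-1)^n\ch H^n_L(\cE_n)=(-1)^n\Omega_n$.
\end{proof}

\section{Chiral Yangians and their classical limits}

\subsection{The vertex algebra $\Y_A$}
We identify $V^{\ot2}[y_1,y_2]$ with $V[y]\ot V[y]$.

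\begin{de}
The \emph{chiral Yangian} $\Y_A$ is the vertex algebra over $\C[\hbar]$ generated by the vector space $V[y]$, subject to the condition that every Serre element \eqref{eq:serre} is regular.
\end{de}

By Lemma \ref{lem:serre}(2), these relations bound the order of locality of each pair of generators. So $\Y_A$ exists as a quotient of a free vertex algebra. For $u\in Vy^d$ we give the mode $u_{(j)}$ degree $1$ and bidegree $(j,d)$, as for $ux^j$. The relations are homogeneous, so $\Y_A=\bigoplus_{n\ge0}\Y_{A,n}$, where each $\Y_{A,n}$ is a bigraded $\prod_jGL(V_j)$-module. Identity \eqref{eq:reg} holds for every element of $\cR$, since it may be multiplied by polynomials in $x_1,x_2$. The Serre elements $(e\ot e)\,\theta_-$ and their multiples by $y_1+y_2$ and $\theta_+\theta_-$ give the precise meaning of \eqref{eq:intro}.

The next result explains the name. Give $Vy^d$ conformal weight $d+1$, and give $\hbar$ weight $0$.

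\begin{prop}
Let $W=\bigoplus_{i\ge0}W_i$ be an $\N$-graded $\Y_A$-module. On $W_0$, the zero modes $E_d=(ey^d)_{(d)}$ satisfy Drinfeld's relation
$$[E_{a+1},E_b]-[E_a,E_{b+1}]=\hbar(E_aE_b+E_bE_a).$$
\end{prop}

\begin{proof}
Put $u_i=x_iy_i$ and $\sigma=x_1+x_2$. The element
$$(e\ot e)\big(u_1-u_2-\hbar\sigma/\zeta\big)=\tfrac12(e\ot e)\big(\sigma\theta_-+(y_1+y_2)\zeta\big)$$
lies in $\cR$. The functions $u_1+u_2$ and $(u_1-u_2)^2-4\hbar^2x_1x_2\zeta^{-2}$ are polynomials in $\hbar$, $\sigma$, $y_1+y_2$, $\zeta^2$, $\zeta\theta_+$ and $\theta_+\theta_-$, so they preserve $\cR$. Hence for every symmetric polynomial $g$ there is $f\in\cR$ with expansion
$$f=(e\ot e)\,g(u_1,u_2)(u_1-u_2-\hbar)+O(x_2/x_1).$$
Apply $\Res_{x_1}\Res_{x_2}$ to \eqref{eq:reg} for $f$. Since $f$ is antisymmetric, the two sides are negatives of each other, so both vanish. On $W_0$ the terms $O(x_2/x_1)$ contribute nothing, because their right-hand mode lowers the degree. Now take $g=u_1^au_2^b+u_1^bu_2^a$.
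\end{proof}

\subsection{Correlation functions}
Let $\K=\C[\hbar]/(\hbar^r)$ again. Define $\cC_n$ to be the span of the bihomogeneous, $O_\circ$-linear, $\fS_n$-equivariant maps
$$\Phi:N\to O_\circ\qquad\text{with}\qquad\Phi(N_{12})\subset O_{12}.$$
Let $\cC_0$ be the dual of $\K$. If $g\in V^{\ot n}[y_1,\dots,y_n]\ot\K$ has $t$-degree $d$, then Lemma \ref{lem:serre}(2) and equivariance give
\begin{equation}\label{eq:pole}
\delta^{k+d}\,\Phi(g)\in O.
\end{equation}
So the homogeneous components of $\cC_n$ are finite-dimensional. We write $\iota$ for expansion in the domain $|x_1|>\dots>|x_n|$.

\begin{prop}\label{prop:corr}
The graded dual of $\Y_{A,n}/\hbar^r\Y_{A,n}$ is isomorphic to $\cC_n$. A functional $\phi$ corresponds to the map $\Phi$ given by
\begin{equation}\label{eq:corr}
\iota\,\Phi(\hbar^i u_1\ot\dots\ot u_n)=\phi\big(\hbar^iY(u_1,x_1)\cdots Y(u_n,x_n)\vac\big),\qquad u_a\in V[y].
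\end{equation}
\end{prop}

\begin{proof}
Let $\phi$ be homogeneous. Multiply the right-hand side of \eqref{eq:corr} by a large even power of $\delta$. By locality the result is a power series, symmetric under simultaneous permutations of the $u_a$ and $x_a$. By homogeneity it is a polynomial. So \eqref{eq:corr} defines an equivariant map $\Phi$.

Let $f$ be a Serre element and $g\in V^{\ot(n-2)}[y_3,\dots,y_n]$. By \eqref{eq:reg}, the expansion of $\Phi(f\ot g)$ is unchanged when $x_1$ and $x_2$ are interchanged in the ordering. Thus it has no pole along $x_1=x_2$, and $\Phi\in\cC_n$. The map $\phi\mapsto\Phi$ is injective because $V[y]$ generates $\Y_A$.

For surjectivity, let $\mathcal T$ be the tensor algebra over $\K$ on $V[x^{\pm1},y]$. Pair $\cC_n$ with $\mathcal T_n=V^{\ot n}[x_a^{\pm1},y_a]\ot\K$ by
$$\langle\Phi,\,x_1^{j_1}\cdots x_n^{j_n}g\rangle=\Res_{x_1}\cdots\Res_{x_n}\,x_1^{j_1}\cdots x_n^{j_n}\,\iota\,\Phi(g).$$
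Let $\Y'$ be the quotient of $\mathcal T$ by the common kernel of these functionals. For $\Phi\in\cC_n$ and $u\in V[y]$, each coefficient of the expansion of $\Phi(u\ot\,\cdot\,)$ at $x_1=\infty$ belongs to $\cC_{n-1}$. The map $\Phi(\hbar\,\cdot\,)$ belongs to $\cC_n$. Hence the kernel is a left ideal, and $\mathcal T$ acts on $\Y'$.

By \eqref{eq:pole}, the $q$-degrees in $\Y'$ are bounded above for each $n$ and each $t$-degree. So the series $u(z)=\sum_j(ux^j)z^{-j-1}$ are fields. They are regular on $1$, by the definition of $\cC_1$. They satisfy \eqref{eq:reg} for all Serre elements, by equivariance and the condition $\Phi(N_{12})\subset O_{12}$. In particular they are mutually local. Finally, $N_{12}$ and $O_{12}$ are stable under $\partial=\sum_a\partial_{x_a}$. So $\cC_n$ is stable under $\Phi\mapsto[\partial,\Phi]$, and $T=-\partial$ descends to a translation operator on $\Y'$.

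By the existence theorem, $\Y'$ is a vertex algebra satisfying the defining relations. It is therefore a quotient of $\Y_A/\hbar^r\Y_A$. Every $\Phi\in\cC_n$ is a functional on $\Y'$ satisfying \eqref{eq:corr}, which proves surjectivity.
\end{proof}

\begin{prop}\label{prop:geom}
There is an isomorphism
$$\Y_{A,n}/\hbar^r\Y_{A,n}\cong H^n_\fm(M)$$
of bigraded $\K$-modules, compatible with the action of $\prod_jGL(V_j)$.
\end{prop}

\begin{proof}
If $\Phi\in\cC_n$ and $f\in M$, then $\Phi(f)$ is antisymmetric and has no pole along $x_1=x_2$. Hence $\Phi(f)\in\delta\Lambda$. Conversely, let $\psi:M\to\delta\Lambda$ be a bihomogeneous $\Lambda$-linear map. By Proposition \ref{prop:bundle}, it extends uniquely to an $O_\circ$-linear map $N\to O_\circ$. The extension is equivariant and sends $N_{12}=\Lambda_{12}M$ into $O_{12}$. So $\cC_n$ is the graded space $\Hom_\Lambda(M,\delta\Lambda)$.

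The canonical module of $\Lambda$ is $\delta\Lambda\,dx_1\cdots dx_n$. Apply graded local duality \cite[\S3.6]{BH} in each $t$-degree. It identifies $\cC_n\,dx_1\cdots dx_n$ with the graded dual of $H^n_\fm(M)$, naturally in $M$. In \eqref{eq:corr}, a functional supported in $q$-degree $i$ gives a map $\Phi\,dx_1\cdots dx_n$ of $q$-degree $-i$, so there is no shift of grading. All homogeneous components are finite-dimensional, and dualizing Proposition \ref{prop:corr} gives the result.
\end{proof}

\subsection{The main theorem}

\begin{thm}\label{thm:main}
Let $A$ be a star-shaped simply-laced generalized Cartan matrix.
\begin{enumerate}
\item The chiral Yangian $\Y_A$ is a free $\C[\hbar]$-module.
\item $\Y_A/\hbar\Y_A$ is isomorphic to the vacuum vertex algebra $\V$ of $\widehat\fu=\fu(\C[x^{\pm1},y])$.
\item $\ch(\Y_A/\hbar\Y_A)=\Omega$.
\item The deformation is nontrivial: after $\hbar$-adic completion, there is no weight-preserving isomorphism of vertex algebras between $\Y_A$ and $\V[\hbar]$.
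\end{enumerate}
\end{thm}

\begin{proof}
(1) By Propositions \ref{prop:loc} and \ref{prop:geom}, for every $r\ge1$ the condition $\hbar^{r-1}w\in\hbar^r\Y_A$ implies $w\in\hbar\Y_A$. So homogeneous lifts of a basis of $\Y_A/\hbar\Y_A$ are linearly independent over $\C[\hbar]$. They span $\Y_A$ by induction on the $t$-degree.

(2) Modulo $\hbar$, a Serre element $f$ is a polynomial. Identity \eqref{eq:reg} for $f$ then says that the bracket of modes vanishes on $x_1^ix_2^jf$ for all $i,j\in\Z$. By Lemma \ref{lem:serre}(3) and Proposition \ref{prop:quad}, these are exactly the defining relations of $\widehat\fu$. So $\V$ satisfies the relations of $\Y_A/\hbar\Y_A$, and we obtain a homomorphism $\Y_A/\hbar\Y_A\to\V$. Conversely, $\Y_A/\hbar\Y_A$ is a $\widehat\fu$-module whose vacuum is killed by $V[x,y]$, hence by $\fu$. This gives the inverse map.

(3) This is the case $r=1$ of Propositions \ref{prop:loc} and \ref{prop:geom}.

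(4) The subalgebra of $\V$ with weights in $\N\alpha_0$ is commutative, by (C4). In $\Y_A$, regularity of $(e\ot e)\,\theta_-$ gives
$$(ey)_{(0)}e-e_{(0)}(ey)=2\hbar\,e_{(-1)}e.$$
The right-hand side is nonzero in the completion, by (1) and (2). So the corresponding subalgebra of $\Y_A$ is not commutative.
\end{proof}

Comparing Theorem \ref{thm:main}(3) with \eqref{eq:H} and \eqref{eq:chV}, we obtain
\begin{equation}\label{eq:pH}
\ch\fp_n=\sum_{|\mu^1|=n}\HH_\mu(q,t)\,\mathbf w^\mu.
\end{equation}

\begin{coro}[PBW theorem]
The vertex algebra $\Y_A$ is strongly and freely generated over $\C[\hbar]$. Its free generators of weight $\beta(\mu)$ have bigraded character $q^{-1}\HH_\mu(q,t)/(1-t)$.
\end{coro}

\begin{proof}
Choose homogeneous lifts of the free generators in Proposition \ref{prop:vac}. The ordered monomials in their negative modes, applied to $\vac$, reduce to a basis of $\V$. By the proof of Theorem \ref{thm:main}(1), they form a basis of $\Y_A$. The count is \eqref{eq:pH}.
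\end{proof}

The classical limit has the following consequences.

\begin{coro}\label{cor:mult}
Let $\beta=\beta(\mu)$.
\begin{enumerate}
\item The root space $\cL_A(\C[x,y])_\beta$ has character $\HH_\mu(q,t)/((1-q)(1-t))$.
\item $\HH_\mu$ is the character of a polynomial $GL_2$-module. In particular its coefficients are nonnegative integers, as predicted in genus zero by \cite[Conjecture 1.2.1(i)]{HLRV1}.
\item If $\beta(\mu')$ is conjugate to $\beta$ under the Weyl group of $A$, then $\HH_{\mu'}=\HH_\mu$.
\item Grade $\widehat{\cL}_A=\cL_A(\C[x^{\pm1}])$ by powers of $x$. Every homogeneous component of its root space of weight $\beta$ has dimension $A_\beta(1)$, where $A_\beta$ is the Kac polynomial of the star-shaped quiver.
\end{enumerate}
\end{coro}

\begin{proof}
Parts (1) and (2) follow from \eqref{eq:pH} and Lemma \ref{lem:p}. Part (3) follows from (1), since the reflection automorphisms preserve the bigrading. For (4), $\C[x^{\pm1}]$ is a retract of $\C[x^{\pm1},y]$, so $\fu(\C[x^{\pm1}])$ is the part of $\widehat\fu$ of $t$-degree zero. By Lemma \ref{lem:p}, the dimension in question is $\HH_\mu(1,0)$. This equals $A_\beta(1)$ by \cite[Theorem 1.3.1]{HLRV2}.
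\end{proof}

\begin{rem}
As a check, take $k=5$, all $N_j=2$, and $\beta=2\alpha_0+\sum_j\alpha_{j,1}$. By Proposition \ref{prop:quad}, the summands $V_J$ with $|J|=3,4,5$ contribute to $\ch\fp_2$, in weight $\beta$, the terms
$$10,\qquad5(q+t),\qquad1+q^2+qt+t^2.$$
Their sum is the polynomial $\HH_{2,5}$ computed from \eqref{eq:Omega} in \cite[\S1.5]{HLRV1}.
\end{rem}

\appendix
\section{Two lemmas on currents}

\begin{lem}\label{lem:tri}
We have $\cL_A(R)=\fn^-\oplus\cL^0\oplus\fn^+$, where $\cL^0=\bigoplus_ih_i(R)\oplus\Omega_R^1/dR$ and $\fn^\pm$ is the Lie algebra generated by the $e_i^\pm(a)$ subject to {\rm(C4)--(C6)}.
\end{lem}

\begin{proof}
Relations (C1)--(C3) make $\bigoplus_ie_i^-(R)\oplus\cL^0\oplus\bigoplus_ie_i^+(R)$ a local Lie algebra. The only nontrivial Jacobi identity involving the center is $b\,d(ac)-bc\,da=ab\,dc$. By \cite{Ka}, the Lie algebra defined by (C1)--(C3) has a triangular decomposition with free positive and negative parts.

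The span of the positive relations (C4)--(C6) is stable under $\cL^0$. By symmetry it suffices to show that it is also stable under every ${\rm ad}\,e_l^-(d)$. Write $e_i=e_i^+$. Direct calculation shows that ${\rm ad}\,e_l^-(d)$ kills the relations (C4) and (C5). It sends $[e_i(a),[e_i(b),e_{i'}(c)]]$ to
$$-2[e_i(abd),e_{i'}(c)]+[e_i(b),e_{i'}(acd)]+[e_i(a),e_{i'}(bcd)]$$
if $l=i$, to $-[e_i(a),e_i(bcd)]$ if $l=i'$, and to $0$ otherwise. The first expression is a combination of relations (C5), and the second is a relation (C4).
\end{proof}

\begin{lem}\label{lem:supp}
Let $R$ be $\C[x,y]$ or $\C[x^{\pm1},y]$, and let $\mathfrak d\subset R^{\ot n}$ be the ideal of the small diagonal. There is an integer $s$ such that every multilinear Lie monomial, viewed as a map $V^{\ot n}\ot R^{\ot n}\to\fu_n(R)$, vanishes on $V^{\ot n}\ot\mathfrak d^s$.
\end{lem}

\begin{proof}
Let $n\ge2$, and write $\{1,\dots,n\}=B\sqcup B'$ with both parts nonempty. A multilinear Lie monomial in $g_1,\dots,g_n$ vanishes in the direct product of the free Lie algebras on $B$ and $B'$. So it is a combination of multilinear monomials, each containing a bracket $[g_a,g_b]$ with $a\in B$ and $b\in B'$.

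By Proposition \ref{prop:quad}, the bracket vanishes on $V^{\ot2}\ot I^k$. Hence the monomial vanishes on $V^{\ot n}\ot\bigcap_{a\in B,\,b\in B'}I_{ab}^k$, where $I_{ab}$ is the ideal of the corresponding diagonal. The sum of these ideals over all decompositions has the small diagonal as its zero set. It therefore contains a power of $\mathfrak d$.
\end{proof}

\end{document}
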